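\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathcal L}}
\def\HH{{\mathcal H}}
\def\VV{{\mathcal V}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fn{{\mathfrak n}}
\def\fz{{\mathfrak z}}
\def\fv{{\mathfrak v}}
\def\fa{{\mathfrak a}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\par\smallskip{\bf Step #1.}\quad}
\newcommand{\rem}{\par\smallskip{\em Remark:}\quad}

\begin{document}
\title{Weighted kernel estimates and multiplier thresholds\\ on Lie groups of polynomial growth}
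\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We lower the smoothness required in the weighted kernel estimates, the multiplier theorem and the Littlewood--Paley theorem for sub-Laplacians on a large class of Lie groups of polynomial growth. On every non-abelian simply connected nilpotent group with dimension at infinity $D$, any order greater than $(D-1)/2$ suffices, and no better bound in terms of $D$ is possible. We also show that the supremum of the ratio between the sharp order and the topological dimension, over all stratified groups of step $s$, is exactly $s/2$, and that the sharp order can grow like the square of the topological dimension.
\end{abstract}

\section{Introduction}\label{intro}

Much of the $L^p$ theory of the Laplacian $\Delta$ on $\R^n$ rests on a single kernel estimate. If $m$ is supported in $[-4,4]$ and $\sigma>n/2$, the convolution kernel $M_t$ of $m(t\Delta)$ satisfies
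\begin{equation}\label{basic}
\|M_t\|_{1}\le C\|m\|_{H^\sigma},\qquad t>0.
\end{equation}
Choose a smooth non-increasing function $\varphi$ on $[0,\infty)$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$, and let $\psi(\xi)=\varphi(\xi/4)-\varphi(\xi)$. A weighted form of \eqref{basic}, applied to the dyadic pieces $\psi(4^{-j}\cdot)\,m$ of a multiplier, leads to the following classical result \cite{Hor}.

\begin{theo}[H\"ormander--Mihlin]\label{HM}
If $\sup_{t>0}\|\psi\,m(t\cdot)\|_{H^\sigma}<\infty$ for some $\sigma>n/2$, then $m(\Delta)$ is of weak type $(1,1)$ and bounded on $L^p(\R^n)$, $1<p<\infty$.
\end{theo}

The Littlewood--Paley theorem follows by a choice of random signs. The order $n/2$ cannot be lowered.

Now let $\LL$ be a sub-Laplacian on a Lie group $G$ of polynomial growth, with local dimension $d$ and dimension at infinity $D$. Furioli, Melzi and Veneruso \cite[Proposition 6]{FMV} proved weighted versions of \eqref{basic} for multipliers with sufficiently many derivatives, and derived from them a Littlewood--Paley theory on $G$. The best order known in this generality is $\frac12\max\{d,D\}$, which goes back to Alexopoulos \cite{Ale} (see also \cite{DOS}). On stratified groups, where $d=D$ is the homogeneous dimension, it is due to Christ \cite{Chr} and to Mauceri and Meda \cite{MaMe}. On the other hand, Martini, M\"uller and Nicolussi Golo \cite{MMN} showed that no order below $\frac12\dim G$ is ever sufficient.

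Between these two bounds the following is known. The sharp order is $\frac12\dim G$ on Heisenberg groups \cite{Heb}, \cite{MS}, on several other groups of step two (see \cite{MM1}) and, by a recent theorem of Han and Yang \cite{HY}, on the Engel group. It is less than $D/2$ on all stratified groups of step two \cite{MM2}, and on some groups of higher step whose bracket satisfies a non-degeneracy condition \cite{Mar}. Very recently Yang \cite{Yang} found a group of step two on which it exceeds $\frac12\dim G$. For a general stratified group of step at least three, as far as we know, the bound $D/2$ has not been improved (compare the introduction of \cite{HY}).

Our main result is Theorem \ref{main}. It gives the estimates of \cite{FMV} with an explicit order, which in the case of \eqref{basic} is any $\sigma>\nu/2$, where:
\begin{itemize}
\item $\nu=D-1$ for {\em every} sub-Laplacian on {\em every} non-abelian simply connected nilpotent group;
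\item $\nu<D$ whenever $D>d$ and $G$ is admissible in the sense of Definition \ref{adm}. This class contains the semidirect products of such nilpotent groups with compact groups, and all simply connected groups of polynomial growth whose nilshadow has step at least three.
\end{itemize}
Smoothness is measured in $C^\sigma$ in general, and in $H^\sigma$ on stratified groups. In the remaining cases we only recover the order $\frac12\max\{d,D\}$. From Theorem \ref{main} we deduce a multiplier theorem (Theorem \ref{mult}) and a Littlewood--Paley theorem (Corollary \ref{lp}) with the same order. For each $D\geq4$ there is a group on which the order $(D-1)/2$ is sharp.

One might still hope for a gain proportional to $D-\dim G$. In the last section we show that this is false. In each step $s\ge2$ there are stratified groups with $D/\dim G\to s$ whose sharp order is at least $D/2-C_sD^{2/3}$ (Theorem \ref{large} and Corollary \ref{ratio}). There are also groups with two generators whose sharp order is at least $\lfloor(\dim G-2)^2/8\rfloor$ (Theorem \ref{quad}).

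\section{Notation and preliminaries}\label{prel}

We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on the group, the vector fields and the exponents that have been fixed. The symbol $\|\cdot\|_p$ denotes an $L^p$ norm, $\|\cdot\|$ a Euclidean or Hilbert norm, $p'$ the conjugate exponent and $\chi_A$ the characteristic function of $A$. The H\"older--Zygmund and $L^2$ Sobolev spaces on $\R$ are denoted by $C^\sigma$ and $H^\sigma$.

Let $G$ be a connected Lie group of polynomial growth, let $X_1,\dots,X_k$ be left-invariant vector fields generating its Lie algebra $\fg$, and let $\LL=-\sum X_j^2$. As in \cite{FMV}, $\rho$ is the control distance, $|x|=\rho(e,x)$, $V(r)$ is the Haar measure of $\{|x|<r\}$, and $X^I$ is a product of $|I|$ of the fields $X_j$. A Lipschitz curve is {\em horizontal} if its velocity is $\sum c_jX_j$ with $\sum c_j^2\le1$. The kernel $M$ of $m(\LL)$ is defined by $m(\LL)f=f*M$, where $f*M(x)=\int f(xa^{-1})M(a)\,da$. It satisfies $M(x^{-1})=M(x)$.

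The next facts can be found in \cite{VSC}. Let $\fh_j$ be the span of the commutators of length at most $j$ of $X_1,\dots,X_k$, with $\fh_0=0$, and let $\kappa$ be the least integer such that $\fh_\kappa=\fg$. Then $V(r)\sim r^D$ for $r\ge1$ and $V(r)\sim r^d$ for $r\le1$, where $d=\sum_{j\ge0}(\dim\fg-\dim\fh_j)$. Moreover
\begin{equation}\label{small}
|\exp Y|\lesssim\|Y\|^{1/\kappa},\qquad Y\in\fg,\ \|Y\|\le1 .
\end{equation}
The heat kernel $p_t$ satisfies
\begin{equation}\label{heat}
|X^Ip_t(x)|\lesssim t^{-|I|/2}V(\sqrt t)^{-1}e^{-|x|^2/Ct}\qquad\text{if $|I|\le1$ or $t\le1$.}
\end{equation}
The kernel of $\cos(\tau\sqrt\LL)$ is supported in $\{|x|\le|\tau|\}$ (see \cite{Mel}). Hence, if $F$ is even and $\hat F$ is a finite measure supported in $[-r,r]$, then
\begin{equation}\label{tail}
\|\chi_{\{|x|\ge R\}}F(\sqrt\LL)p_t\|_2\le\|F\|_\infty\|\chi_{\{|x|\ge R/2\}}p_t\|_2\lesssim\|F\|_\infty V(\sqrt t)^{-1/2}e^{-R^2/Ct},\qquad R\ge2r.
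\end{equation}

We speak of the {\em nilpotent case} when $G$ is nilpotent, simply connected and non-abelian. We speak of the {\em stratified case} when, in addition, $X_1,\dots,X_k$ span the first layer of a stratification $\fg=\fg_1\oplus\dots\oplus\fg_s$. In the latter case dilations are written $\lambda\cdot x$, and the squared $L^2$ norm of the kernel of $F(\sqrt\LL)$ is a constant times $\int_0^\infty|F(\xi)|^2\xi^{D-1}d\xi$ (see \cite{Chr}).

\begin{defi}\label{adm}
Let $N$ be a simply connected nilpotent Lie group of step $s\ge2$, with lower central series $\fn=\fn_1\supset\dots\supset\fn_s\ne0$, and let $K$ be a compact Lie group acting on $N$ by automorphisms. We call $G$ admissible if, for some such $N$ and $K$, it is a closed cocompact subgroup of $N\rtimes K$ containing $\exp\fn_{s-1}$.
\end{defi}

The groups $N\rtimes K$, with $K$ connected, are admissible. If $G$ is simply connected, the nilshadow construction (see \cite[Chapter III]{DER}, \cite{Bre}) provides a torus ${\mathbb T}$ of automorphisms of $G$ such that $G\rtimes{\mathbb T}=N\rtimes K$, where $N$ is the nilshadow and $K$ is compact. Since ${\mathbb T}$ is abelian, $G$ contains $[N,N]$. So $G$ is admissible if $N$ has step at least three.

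For the rest of this section $G$ is admissible. Word metrics on closed cocompact subgroups are quasi-isometric to that of the ambient group. So the known shape of large balls in $N$ gives
\begin{equation}\label{big}
|\exp Y|\lesssim1+\|Y\|^{1/j},\qquad Y\in\fn_j,\quad j=s-1,\,s.
\end{equation}
Put $\fz=\fn_s$ and $\fa=\fn/\fn_2$, and fix a $K$-invariant scalar product on $\fn$. We choose a $K$-invariant complement $\fv$ of $\fz$ in $\fn_{s-1}$, a linear form $\ell$ on $\fn$ whose restriction to $\fz$ has norm one, and two integers $w,w'$, as follows.
\begin{itemize}
\item In the nilpotent case we take $N=G$ and $K$ trivial. We let $w$ be the least integer with $\fz\subset\fh_w$, and $w'=s-1$. We require that $\ell=0$ on $\fh_{w-1}$ and that $\fv$ be spanned by commutators of length $s-1$ of the $X_j$.
\item Otherwise $\fv$ and $\ell$ are arbitrary, $w=1$ and $w'=\kappa$.
\end{itemize}
In both cases $\fv\subset\fh_{w'}$ and $w\le s$.

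\begin{lem}\label{dims}
In the nilpotent case, either we are in the stratified case or $D-d\ge\max\{1,s-w\}$.
\end{lem}

\begin{proof}
Let $\fg_j$ be the span of the commutators of length exactly $j$. Then $\fn_j=\fg_j+\fn_{j+1}$, so $\fh_j+\fn_{j+1}=\fn$. Since $D=\sum_{j\ge1}\dim\fn_j$, we get $D-d=\sum_{j\ge1}\dim(\fh_j\cap\fn_{j+1})$. If this number is zero, the sum of the $\fg_j$ is direct and is a stratification. Finally, $\fz\subset\fh_j\cap\fn_{j+1}$ for $w\le j\le s-1$.
\end{proof}

For $x=\exp(\Xi)g\in G$, with $\Xi\in\fn$ and $g\in K$, we put
\[
y(x)=\Xi+\fn_2\in\fa,\qquad u(x)=\ell(\Xi).
\]
Fix a complement of $\fz$ in $\fn$ contained in $\ker\ell$, and let $G'$ be the set of those $x\in G$ for which $\Xi$ lies in this complement. The map $(Z,x')\mapsto\exp(Z)x'$ identifies $\fz\times G'$ with $G$. In these coordinates the Haar measure is a product $dZ\,dx'$, the function $y$ depends only on $x'$, and $u=\ell(Z)$. For a function $f$ on $G$ we denote by $\hat f(\mu,x')$, $\mu\in\fz^*$, its unitary Fourier transform in $Z$. Fourier multipliers in $\mu$ commute with all functions of $\LL$, because left translations do.

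Write $[A_1,\dots,A_j]=[A_1,[A_2,\dots,A_j]]$. Let $x(\tau)=n(\tau)g(\tau)$ be a horizontal curve, and let $A=n^{-1}\dot n$. Then $\|A\|\lesssim1$, the class of $A$ in $\fa$ is the derivative of $y(x(\tau))$, and $A\in\fh_1$ in the nilpotent case. If $x(0)=e$, the Chen--Strichartz formula \cite{Str} gives
\begin{equation}\label{chen}
u(x(r))=\sum_{j=1}^s\ \sum_{\pi\in S_j}c_\pi\int_{0<\tau_1<\dots<\tau_j<r}\ell\big([A(\tau_{\pi(1)}),\dots,A(\tau_{\pi(j)})]\big)\,d\tau
\end{equation}
with universal coefficients $c_\pi$. In particular
\begin{equation}\label{yu}
\|y(x_1)-y(x_2)\|\lesssim\rho(x_1,x_2),\qquad|u(x)|\lesssim|x|^w+|x|^s.
\end{equation}

To each $t>0$ we attach the numbers
\[
\lambda=t^{-1/2},\qquad P=V(\sqrt t)^{-1/2},\qquad
(h,b)=\begin{cases}(\lambda^{s-1},\lambda^s)&\text{if }\lambda\le1,\\(\lambda^{w'},\lambda^w)&\text{if }\lambda\ge1.\end{cases}
\]
By \eqref{heat} and \eqref{yu},
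\begin{equation}\label{upt}
\|p_t\|_2\lesssim P,\qquad\|u\,p_t\|_2\lesssim P/b.
\end{equation}
We also need derivatives of high order in the directions of $\fn_{s-1}$. Estimates of this kind are studied in \cite{DER} and \cite{Dun}; we include a proof of the case that we use.

\begin{prop}\label{deriv}
Let $j\in\N$, and let $Y\in\fv$ and $Z\in\fz$ be unit vectors. For every $t>0$,
\[
\|Y^je^{-t\LL}\|_{2\to2}\lesssim h^j,\qquad
\|Ze^{-t\LL}\|_{2\to2}\lesssim\begin{cases}\lambda^s&\text{if }\lambda\le1,\\ \lambda^\kappa&\text{if }\lambda\ge1.\end{cases}
\]
\end{prop}

\begin{proof}
For $\lambda\ge1$ this follows from \eqref{heat}, since $Y\in\fh_{w'}$ and $Z\in\fh_\kappa$. Let $\lambda\le1$. For $Y=Y'+Y''\in\fv\oplus\fz$ put
\[
q(Y)=\lambda^{s-1}\|Y'\|+\lambda^s\|Y''\|,\qquad\nabla_Yf(x)=f(x\exp Y)-f(x).
\]
We show that $\|Y^je^{-t\LL}\|_{2\to2}\lesssim q(Y)^j$.

If $a=ng\in G$, then $\Ad_aY=\Ad_gY+[y(a),\Ad_gY']$, so that $q(\Ad_aY)\lesssim(1+\lambda|a|)q(Y)$. Let $\beta=1/(s\kappa)$. By \eqref{small} and \eqref{big}, applied to $Y'$ and $Y''$, we have $\lambda|\exp Y|\lesssim q(Y)^\beta$ if $q(Y)\le1$. Fix an integer $J>j/\beta$. Integration of the gradient bound in \eqref{heat} along a geodesic gives
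\begin{equation}\label{hold}
\int_G(1+\lambda|a|)^J\,|\nabla_Yp_{t/J}(a)|\,da\lesssim q(Y)^\beta\qquad\text{if }q(Y)\le1 .
\end{equation}
We claim that, for $1\le i\le J$ and $Y_1,\dots,Y_i\in\fn_{s-1}$,
\[
\|\nabla_{Y_i}\cdots\nabla_{Y_1}p_{it/J}\|_1\lesssim\max_l\,q(Y_l)^{i\beta}.
\]
This is trivial if some $q(Y_l)$ exceeds $1$. Otherwise it follows by induction on $i$ from \eqref{hold} and the identity
\[
\nabla_{Y_i}\cdots\nabla_{Y_1}(f*p_{t/J})(x)=\int_G(\nabla_{\Ad_aY_i}\cdots\nabla_{\Ad_aY_2}f)(xa^{-1})\,\nabla_{Y_1}p_{t/J}(a)\,da .
\]
Thus $\|\nabla_{\tau Y}^Je^{-t\LL}\|_{2\to2}\lesssim(\tau q(Y))^{J\beta}$ for $\tau>0$. For $l\in\N$ let $\Pi_l$ be the spectral projection of the self-adjoint operator $-iY$ for the set $2^l\le|\xi|/q(Y)<2^{l+1}$. The choice $\tau=2^{-l}/q(Y)$ gives $\|\Pi_le^{-t\LL}\|_{2\to2}\lesssim2^{-lJ\beta}$. We multiply by $(2^{l+1}q(Y))^j$ and sum over $l$; the rest of the spectrum contributes at most $q(Y)^j$.
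\end{proof}

\section{Weighted estimates}\label{weighted}

The order $\frac12\max\{d,D\}$ comes from the Cauchy--Schwarz inequality on a ball. We shall see that most of the $L^2$ mass of a wave lies in a thin slice of this ball, where $|u|$ is small. This takes three lemmas. The first confines the part of the wave with frequency $\mu$ to a certain region. The second shows that a confined wave travels along confined curves. The third shows that, for most $\mu$, the function $u$ stays small along such curves.

In these lemmas $G$ is admissible. The bracket induces multilinear maps $\fa\times\fn_{s-1}\to\fz$ and $\fa^s\to\fz$. For $\mu\in\fz^*$ and $y\in\fa$ let $B_\mu(y)$ be the norm of the linear form $Y\mapsto\mu([y,Y])$ on $\fv$. Then $B_\mu^2$ is a quadratic form on $\fa$, and
\begin{equation}\label{Bmu}
|\mu([y,Y])|\lesssim B_\mu(y)\|Y\|,\qquad Y\in\fn_{s-1}.
\end{equation}
The first lemma uses an idea of Hebisch \cite{Heb}, developed in \cite{Mar}: the difference of a left- and a right-invariant field acts as a weight.

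\begin{lem}\label{confine}
Let $j\in\N$, let $F$ be a bounded Borel function and let $f=F(\sqrt\LL)p_t$. Then
\[
\|B_\mu(y)^j\hat f\|_2\lesssim h^jP\|F\|_\infty .
\]
\end{lem}

\begin{proof}
For a unit vector $Y\in\fv$, let $\tilde Y$ and $Y^\sharp$ be the vector fields on $G$ whose flows are $ng\mapsto\exp(\tau Y)ng$ and $ng\mapsto n\exp(\tau Y)g$. They commute. Since $\Ad_nY=Y+[y,Y]$, the field $Y^\sharp-\tilde Y$ is the derivative in $Z$ in the direction $[y,Y]$, and it multiplies $\hat f$ by $i\mu([y,Y])$. So it is enough to bound $\|(Y^\sharp)^l\tilde Y^{j-l}f\|_2$ for $0\le l\le j$.

At the point $ng$ the operator $(Y^\sharp)^l$ agrees with the left-invariant operator $(\Ad_{g^{-1}}Y)^l$. The latter is a linear combination, with bounded coefficients, of finitely many fixed powers $W^l$, $W\in\fv$. Since $\tilde Y$ generates left translations,
\[
W^l\tilde Y^{j-l}f=W^le^{-t\LL/2}F(\sqrt\LL)\,\tilde Y^{j-l}p_{t/2}.
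\]
By the symmetry of the heat kernel, $\|\tilde Y^{j-l}p_{t/2}\|_2=\|Y^{j-l}e^{-t\LL/4}p_{t/4}\|_2$. Two applications of Proposition \ref{deriv} complete the proof.
\end{proof}

\begin{lem}\label{chain}
Let $\Omega,S\subset G$ be open, $r>0$ and $J$ a positive integer. Let $S^*$ be the set of the endpoints $x_J$ of all chains $x_0,\dots,x_J$ in $\Omega$ with $x_0\in S$ and $\rho(x_{i-1},x_i)<2r/J$. For $f\in L^2(G)$ and $|\tau|\le r$,
\[
\|\chi_{G\setminus S^*}\cos(\tau\sqrt\LL)f\|_2\le\|\chi_{G\setminus S}f\|_2+3J^2\sup_{|\tau'|\le r}\|\chi_{G\setminus\Omega}\cos(\tau'\sqrt\LL)f\|_2 .
\]
\end{lem}

\begin{proof}
Call the supremum $\eps$. Put $f_i=\chi_\Omega\cos(i\tau\sqrt\LL/J)f$ and $A=\chi_\Omega\cos(\tau\sqrt\LL/J)\chi_\Omega$. The operator $A$ is a self-adjoint contraction. By the addition formula for the cosine,
\[
f_1=Af_0+e_0,\qquad f_{i+1}=2Af_i-f_{i-1}+e_i\quad(1\le i<J),
\]
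with $\|e_i\|_2\le2\eps$. Let ${\mathcal T}_i$ and ${\mathcal U}_i$ be the Chebyshev polynomials of the first and second kind. Then
\[
f_J={\mathcal T}_J(A)f_0+\sum_{i=0}^{J-1}{\mathcal U}_{J-1-i}(A)e_i .
\]
On $[-1,1]$ we have $|{\mathcal T}_J|\le1$ and $|{\mathcal U}_i|\le i+1$. By finite propagation speed, ${\mathcal T}_J(A)(\chi_Sf_0)$ vanishes outside $S^*$. Finally $\|\cos(\tau\sqrt\LL)f-f_J\|_2\le\eps$.
\end{proof}

For $\mu\in\fz^*$ we define
\[
\Theta(\mu)=\sup\left\{\frac{|\ell([y_1,\dots,y_s])|}{1+\max_iB_\mu(y_i)}\ :\ y_i\in\fa,\ \|y_i\|\le1\right\}.
\]
This function is continuous, and it is clear that
\begin{equation}\label{slow}
\Theta(\mu)\lesssim(1+\|\mu-\mu'\|)\,\Theta(\mu'),\qquad\Theta(\mu)\le\Theta(\mu/a)\le a\,\Theta(\mu)\quad(a\ge1).
\end{equation}
We also write $\ell$ for the restriction of $\ell$ to $\fz$.

\begin{lem}\label{geom}
Let $\mu\in\fz^*$. The following estimates hold uniformly in $\mu$.
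\begin{itemize}
\item[i)] Let $r\ge1$, $r_0\geq0$, and let $x:[0,r]\to G$ be a horizontal curve with $x(0)=e$. If $y(x(\tau))$ stays within distance $r_0$ of the set $\{B_\mu\le r\}$, then
\[
|u(x(r))|\lesssim\Theta(\mu)r^s+(1+r_0)r^{s-1}.
\]
\item[ii)] For $0<\theta\le1$, the set $\{a\in\R:\Theta(\mu+a\ell)>\theta\}$ has measure $\lesssim\theta^{-1}\log(2/\theta)$.
\end{itemize}
\end{lem}

\begin{proof}
i) Take an orthonormal basis $(e_i)$ of $\fa$ which diagonalizes $B_\mu^2$. The coordinates $y^i(\tau)$ of $y(x(\tau))$ satisfy $|\dot y^i|\lesssim1$ and $|y^i|\le r/B_\mu(e_i)+r_0$. Therefore
\[
|y^i|\lesssim\frac r{1+B_\mu(e_i)}+r_0 .
\]
The terms of \eqref{chen} with $j<s$ are $O(r^{s-1})$. Those with $j=s$ are linear combinations of the products
\[
\ell([e_{i_{\pi(1)}},\dots,e_{i_{\pi(s)}}])\int_{0<\tau_1<\dots<\tau_s<r}\dot y^{i_1}(\tau_1)\cdots\dot y^{i_s}(\tau_s)\,d\tau .
\]
Choose $l$ so that $B_\mu(e_{i_l})$ is largest, and integrate first in $\tau_l$. This shows that the integral is $O(r^{s-1}\sup|y^{i_l}|)$, and i) follows from the definition of $\Theta$.

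ii) For $R=1,2,4,\dots$ let $E_R$ be the set of all $a$ for which there are $y_1,\dots,y_s$ in the unit ball of $\fa$ with
\[
B_{\mu+a\ell}(y_l)\le2R\quad(1\le l\le s),\qquad|\ell([y_1,\dots,y_s])|>\theta R .
\]
These sets cover the set in ii), and they are empty unless $R\lesssim1/\theta$. So it suffices to cover each $E_R$ by $q=\dim\fa$ intervals of length $O(1/\theta)$.

Take $a_0,\dots,a_q\in E_R$, let $y_{i,1},\dots,y_{i,s}$ be vectors corresponding to $a_i$, and put
\[
Z_{ij}=[y_{j,1},y_{i,2},\dots,y_{i,s}].
\]
By \eqref{Bmu}, $|(\mu+a_j\ell)(Z_{ij})|\lesssim R$. On the other hand, by the Jacobi identity, $\ad[y_{i,2},\dots,y_{i,s}]$ is a signed sum of products of $\ad y_{i,2},\dots,\ad y_{i,s}$ in various orders. Thus $Z_{ij}$ is also a sum of terms $[y_{i,l},Y]$ with $l\ge2$, $Y\in\fn_{s-1}$ and $\|Y\|\lesssim1$. So \eqref{Bmu} gives $|(\mu+a_i\ell)(Z_{ij})|\lesssim R$ as well. By subtraction,
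\[
|a_i-a_j|\,|\ell(Z_{ij})|\lesssim R .
\]
The matrix $(\ell(Z_{ij}))$ is obtained by evaluating $q+1$ linear forms on $\fa$ at $q+1$ vectors. It is therefore singular, and cannot be strictly diagonally dominant. Its diagonal entries exceed $\theta R$ in modulus. Hence $|\ell(Z_{ij})|\ge\theta R/q$ for some $i\ne j$, and then $|a_i-a_j|\le C/\theta$. So a subset of $E_R$ with mutual distances greater than $C/\theta$ has at most $q$ points, and a maximal such subset provides the cover.
\end{proof}

We return to an arbitrary connected Lie group of polynomial growth, and put
\begin{equation}\label{nu}
\nu=\begin{cases}D-1&\text{in the nilpotent case,}\\[2pt]
D-\min\{1,(D-d)/\kappa\}&\text{if $G$ is any other admissible group and $D>d$,}\\[2pt]
\max\{d,D\}&\text{otherwise.}\end{cases}
\end{equation}

\begin{theo}\label{main}
Let $\alpha\ge0$, $\sigma>\alpha+\nu/2$, $1\le p\le\infty$, and let $I$ be a multi-index. If $m\in C^\sigma$ is supported in $[-4,4]$, then the kernel $M_t$ of $m(t\LL)$ satisfies
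\begin{equation}\label{est}
\big\|(1+|\cdot|/\sqrt t)^\alpha X^IM_t\big\|_p\lesssim t^{-|I|/2}\,V(\sqrt t)^{-1/p'}\,\|m\|_{C^\sigma}
\end{equation}
for all $t>0$ if $|I|\le1$, and for $0<t\le1$ if $|I|\ge2$. In the stratified case \eqref{est} holds for all $t>0$, with $H^\sigma$ in place of $C^\sigma$.
\end{theo}

\rem The support condition can be removed by a dyadic decomposition. Extend $\varphi$ as an even function, and apply \eqref{est} to $\varphi m$ at time $t$ and to $\psi\,m(4^j\cdot)$ at time $4^{-j}t$. This gives \eqref{est} for any $m$, with $\|m\|_{C^\sigma}$ replaced by
\[
\|\varphi m\|_{C^\sigma}+\sum_{j\ge0}2^{j(|I|+\max\{d,D\}/p')}\|\psi\,m(4^j\cdot)\|_{C^\sigma}.
\]
Since $1+|x|\le(1+\sqrt t)(1+|x|/\sqrt t)$, this contains \cite[Proposition 6]{FMV}.

\begin{proof}
We divide the argument into five steps.

\step1 We reduce the theorem to an estimate on a ball, along the lines of \cite{Ale} and \cite{FMV}. If $M'_t$ is the kernel associated with $e^\xi m(\xi)$, then $X^IM_t=M'_t*X^Ip_t$. The weight in \eqref{est} is submultiplicative, so by \eqref{heat} and Young's inequality we may assume that $p=1$ and $|I|=0$. In the stratified case we may also assume, by homogeneity, that $t=1$.

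Put $\|F\|_*=\|F\|_2$ in the stratified case, and $\|F\|_*=\|F\|_2+\|F\|_\infty$ otherwise. The even function $H(\xi)=e^{\xi^2}m(\xi^2)$ is supported in $[-2,2]$, and $M_t=H(\sqrt{t\LL})p_t$. The map $m\mapsto H$ is bounded in the norm of $C^\sigma$. It is also bounded in the norm of $H^\sigma$ for $\sigma\ge1$, by the chain rule and interpolation; note that $\sigma>3/2$ in the stratified case. A dyadic decomposition of $\hat H$ gives $H=\sum_{T=1,2,4,\dots}F_T$, where $F_T$ is even, $\supp\hat F_T\subset[-T,T]$, and $\|F_T\|_*$ is at most $CT^{-\sigma}$ times the norm of $m$. Fix $T$ and write
\[
F=F_T,\qquad f=F(\sqrt{t\LL})p_t,\qquad r=T\sqrt t,\qquad P=V(\sqrt t)^{-1/2}.
\]
We have
\begin{equation}\label{triv}
\|F\|_\infty+\|\hat F\|_1\lesssim T^{1/2}\|F\|_2,\qquad\|f\|_2\lesssim P\|F\|_* .
\end{equation}
By \eqref{tail} and the Cauchy--Schwarz inequality on dyadic annuli,
\[
\int_{|x|\ge2r}(1+|x|/\sqrt t)^\alpha|f|\,dx\lesssim\|F\|_\infty\sum_{l\ge1}(2^lT)^Ce^{-4^lT^2/C}\lesssim\|F\|_* .
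\]
So it suffices to prove that, for every $\eps\in(0,1)$,
\begin{equation}\label{goal}
\int_{|x|<2r}|f|\,dx\lesssim T^{\nu/2+\eps}\|F\|_* .
\end{equation}
By \eqref{triv},
\begin{equation}\label{cs}
\int_{|x|<2r}|f|\,dx\lesssim V(r)^{1/2}P\|F\|_* .
\end{equation}
This proves \eqref{goal} if $\nu=\max\{d,D\}$. It also does so if $r<1$: then $V(r)P^2\sim T^d$, we are not in the stratified case, and $d\le\nu$ by \eqref{nu} and Lemma \ref{dims}.

From now on we are in one of the first two cases of \eqref{nu}, and $r\ge1$. With $\lambda,h,b$ as in Section \ref{prel} and $c=\max\{0,w'-w\}$, put
\[
\eta=\frac hr,\qquad\delta=\begin{cases}1/T&\text{if }\lambda\le1,\\ \lambda^c/r&\text{if }\lambda\ge1.\end{cases}
\]
Since $T=\lambda r$, one checks in both cases that
\begin{equation}\label{delta}
\max\Big\{\frac1r,\ \frac1T,\ \frac1{\eta r^s},\ \frac\eta b\Big\}\le\delta .
\end{equation}
Moreover, by Proposition \ref{deriv},
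\begin{equation}\label{freq}
\big\|\,\|\mu\|\,\hat p_t\big\|_2\lesssim T^\kappa\eta P .
\end{equation}

\step2 We locate the part of $f$ whose frequency is close to a given point. Fix a lattice $\Lambda$ in $\fz^*$ and a function $0\le\Phi\in C_c^\infty(\fz^*)$ with $\sum_{\omega\in\Lambda}\Phi(\cdot-\omega)=1$. Let $\Phi_\omega$ be the Fourier multiplier operator with symbol $\Phi(\mu/\eta-\omega)$. We claim that there is a constant $C_0$ such that, for every $j\in\N$ and uniformly in $\omega\in\Lambda$,
\begin{equation}\label{loc}
\big\|\chi_{\{|u|>C_0T^\eps(\Theta(\omega)+\delta)r^s\}}\Phi_\omega f\big\|_2\lesssim T^{-j}P\|F\|_2 .
\end{equation}
We apply Lemma \ref{chain} to $\Phi_\omega p_t$, with $J=\lceil T\rceil$ and
\[
\Omega=\{x:B_\omega(y(x))<T^\eps r\},\qquad S=\{\exp(Z)x:\ Z\in\fz,\ \|Z\|<T^\eps/\eta,\ |x|<T^\eps\sqrt t\}.
\]
The operator $\Phi_\omega$ is a convolution in $Z$. The modulus of its kernel is a fixed rapidly decreasing function, dilated to the scale $1/\eta$ with its $L^1$ norm preserved. Together with \eqref{heat} this gives $\|\chi_{G\setminus S}\Phi_\omega p_t\|_2\lesssim T^{-j}P$ for all $j$.

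On the support of the symbol of $\Phi_\omega$ we have $B_\omega(y)\lesssim B_\mu(y)/\eta+\|y\|$. We use Lemma \ref{confine} for the first term, and \eqref{yu} and \eqref{tail} for the second. We obtain, for all $j$,
\[
\|B_\omega(y)^j\cos(\tau\sqrt\LL)\Phi_\omega p_t\|_2\lesssim r^jP,\qquad|\tau|\le r .
\]
So the $L^2$ norm of $\cos(\tau\sqrt\LL)\Phi_\omega p_t$ outside $\Omega$ is $O(T^{-j}P)$ for all $j$. By Lemma \ref{chain}, the same is true outside $S^*$. Since
\[
\Phi_\omega f=\frac1{2\pi}\int_{-T}^T\hat F(\tau)\cos(\tau\sqrt{t\LL})\Phi_\omega p_t\,d\tau,
\]
it remains, by \eqref{triv}, to bound $u$ on $S^*$.

Let $x_0,\dots,x_J$ be a chain as in Lemma \ref{chain}, and let $Z$ be associated with $x_0$ as in the definition of $S$. Join the points $e,\exp(-Z)x_0,\dots,\exp(-Z)x_J$ by geodesics. We get a horizontal curve of length at most $3r$, along which $y$ stays within distance $CT^\eps\sqrt t$ of the set $\{B_{\omega/T^\eps}\le r\}$. By Lemma \ref{geom} i), \eqref{slow} and \eqref{delta},
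\[
|u(x_J)|\lesssim T^\eps/\eta+\Theta(\omega/T^\eps)r^s+(1+T^\eps\sqrt t)r^{s-1}\lesssim T^\eps(\Theta(\omega)+\delta)r^s .
\]
This proves \eqref{loc}. By \eqref{yu} we may take $C_0$ so large that $|u|\le C_0r^s$ on $\{|x|<2r\}$.

\step3 We show that, if $\delta\le\theta\le1$, then
\begin{equation}\label{mass}
\int_{|u|>2C_0T^\eps\theta r^s}|f|^2dx\lesssim\frac\delta\theta\,\log(2T)\,P^2\|F\|_*^2 .
\end{equation}
Let $\Lambda'$ be the set of all $\omega\in\Lambda$ such that $\Theta(\omega)\le\theta$ and $\omega+\supp\Phi$ meets the closed ball of radius $T^{\kappa+1}$ about the origin. Its cardinality is $O(T^C)$. By \eqref{loc} and $1/T\le\delta$, the function $\sum_{\Lambda'}\Phi_\omega f$ satisfies \eqref{mass}.

The symbol of $1-\sum_{\Lambda'}\Phi_\omega$ lies between $0$ and $1$. By \eqref{slow}, it vanishes outside
\[
\{\|\mu\|>T^{\kappa+1}\eta\}\cup\eta E,\qquad\text{where }E=\{\Theta>c_0\theta\}
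\]
and $c_0\in(0,1]$ is a constant. By \eqref{freq} and \eqref{triv}, the integral of $|\hat f|^2$ over the first set is $\lesssim T^{-2}P^2\|F\|_\infty^2\lesssim\delta P^2\|F\|_2^2$.

Put $L=\theta^{-1}\log(2T)$. Since $\theta\ge1/T$, Lemma \ref{geom} ii) shows that $\eta E$ meets each line parallel to $\ell$ in a set of length $\lesssim\eta L$. On each such line we use the inequality $\|v\|_\infty^2\le2\|v\|_2\|v'\|_2$. We then integrate in the remaining variables and apply the Cauchy--Schwarz inequality and \eqref{upt}. This gives
\begin{equation}\label{trace}
\|\chi_{\eta E}\,\hat p_t\|_2^2\lesssim\eta L\,\|p_t\|_2\|u\,p_t\|_2\lesssim\frac\eta b\,LP^2 .
\end{equation}
Since $\|\chi_{\eta E}\hat f\|_2\le\|F\|_\infty\|\chi_{\eta E}\,\hat p_t\|_2$ and $\eta/b\le\delta$, this proves \eqref{mass} outside the stratified case.

\step4 In the stratified case we have $t=b=1$, and we must show that $\|\chi_{\eta E}\hat f\|_2^2\lesssim\eta L\|F\|_2^2$. We average over dilations; a similar device is used in \cite[Lemma 2.2]{Yang}. Keep $E$ fixed and let $\eta>0$ vary, noting that \eqref{trace} holds for every $\eta$.

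For a bounded Borel set $A\subset[0,\infty)$ let $K_A$ be the kernel of $\chi_A(\sqrt\LL)$, and put $\varrho_\eta(A)=\|\chi_{\eta E}\hat K_A\|_2^2$. By the spectral theorem $\varrho_\eta$ is a measure, and
\[
\|\chi_{\eta E}\hat f\|_2^2=\int|F(\xi)|^2e^{-2\xi^2}d\varrho_\eta(\xi).
\]
By \eqref{slow} the set $E$ is star-shaped, so $\varrho_\eta$ increases with $\eta$. Homogeneity gives $\varrho_{a^s\eta}(aA)=a^D\varrho_\eta(A)$ for $a>0$. By \eqref{trace} we have $\varrho_\eta([0,1])\lesssim\eta L$, and therefore $\varrho_\eta([0,a])\lesssim a^{D-s}\eta L$. If $A\subset[\xi,2\xi]$, Fubini's theorem yields
\[
\varrho_\eta(A)\le\int_1^2\varrho_{2^s\eta}(aA)\,da\lesssim\frac{|A|}\xi\,\varrho_{2^s\eta}([0,4\xi])\lesssim|A|\,\xi^{D-s-1}\eta L .
\]
Thus $d\varrho_\eta\lesssim\eta L\,\xi^{D-s-1}d\xi$. Since $D\ge s+1$, the required bound follows.

\step5 We prove \eqref{goal}. First we observe that
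\begin{equation}\label{slab}
|\{x:|x|<2r,\ |u(x)|\le\theta r^s\}|\lesssim\theta\,V(r),\qquad\theta>0 .
\end{equation}
Indeed, let $Z\in\fz$ be the unit vector with $\ell(Z)=1$. The left translates of this set by $\exp(3j\theta r^sZ)$, for the integers $0\le j\le1/\theta$, are pairwise disjoint, and by \eqref{big} they lie in $\{|x|<Cr\}$.

Suppose that $\delta\le1$. We cut the ball $\{|x|<2r\}$ along the levels $|u|=2C_0T^\eps\theta r^s$, where $\theta=\delta,2\delta,4\delta,\dots$ and $\theta\le1$. On each of the $O(\log2T)$ pieces we use the Cauchy--Schwarz inequality and \eqref{slab}, together with \eqref{triv} on the innermost piece and \eqref{mass} on the others. If $\delta>1$ we use \eqref{cs}. In both cases
\[
\int_{|x|<2r}|f|\,dx\lesssim T^\eps\big(\min\{1,\delta\}\,V(r)P^2\big)^{1/2}\|F\|_* .
\]
If $\lambda\le1$, then $\delta V(r)P^2\sim T^{D-1}\le T^\nu$. If $\lambda>1$, we are not in the stratified case. Put $\vartheta=D-\nu\in(0,1]$. Then $(c+1)\vartheta\le D-d$: this is Lemma \ref{dims} in the nilpotent case, and otherwise $c+1=\kappa$. Hence
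\[
\min\{1,\delta\}\,V(r)P^2\lesssim\delta^\vartheta r^D\lambda^d=r^\nu\lambda^{d+c\vartheta}\le(r\lambda)^\nu=T^\nu .
\]
This proves \eqref{goal} and the theorem.
\end{proof}

\section{Multipliers and Littlewood--Paley decomposition}\label{multipliers}

Let $\psi$ be as in the Introduction, and let $\nu$ be given by \eqref{nu}.

\begin{theo}\label{mult}
Let $\sigma>\nu/2$, and let $m$ be a function on $[0,\infty)$ with $m(0)=0$. Then, for $1<p<\infty$,
\begin{equation}\label{mh}
\|m(\LL)\|_{p\to p}\lesssim\sup_{t>0}\|\psi\,m(t\cdot)\|_{C^\sigma},
\end{equation}
and the weak type $(1,1)$ norm of $m(\LL)$ satisfies the same bound. In the stratified case $C^\sigma$ can be replaced by $H^\sigma$.
\end{theo}

\begin{proof}
Let the supremum be $1$, and choose $0<\alpha<\sigma-\nu/2$. For $j\in\Z$ let $K_j$ be the kernel of $\psi(4^{-j}\LL)m(\LL)$. By Theorem \ref{main},
\[
\|(1+2^j|\cdot|)^\alpha K_j\|_1\lesssim1,\qquad\|X_iK_j\|_1\lesssim2^j .
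\]
Since $K_j(x^{-1})=K_j(x)$, it follows that
\[
\int_{|x|>2|a|}|K_j(a^{-1}x)-K_j(x)|\,dx\lesssim\min\{2^j|a|,(2^j|a|)^{-\alpha}\}.
\]
The sum over $j$ is bounded uniformly in $a\in G$. The Calder\'on--Zygmund theorem on spaces of homogeneous type \cite{CW} and duality give the result.
\end{proof}

\begin{coro}\label{lp}
Let $\sigma>\nu/2$, and let $\varphi_0\in C^\sigma$ be equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$. Put $S_j=\varphi_0(4^{-j}\LL)$ and $\Delta_j=S_{j+1}-S_j$. These operators are uniformly bounded on $L^p(G)$ for $1\le p\le\infty$, and for $1<p<\infty$
\[
\|f\|_p\sim\|S_0f\|_p+\Big\|\Big(\sum_{j\ge0}|\Delta_jf|^2\Big)^{1/2}\Big\|_p,\qquad f\in L^p(G).
\]
\end{coro}

\begin{proof}
The first assertion follows from Theorem \ref{main}. Theorem \ref{mult} applies to $\sum\pm\Delta_j$, uniformly in the signs, so Khintchine's inequality bounds the right-hand side by $\|f\|_p$. The same square function estimate holds for $\tilde\Delta_j=\tilde\psi(4^{-j}\LL)$, where $\tilde\psi\in C_c^\infty(0,\infty)$ is real and equals $1$ on $[\frac14,4]$. The opposite inequality follows by duality and density from the identity $\langle f,g\rangle=\langle S_0f,g\rangle+\sum_j\langle\Delta_jf,\tilde\Delta_jg\rangle$, valid on $L^2(G)$.
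\end{proof}

\section{Lower bounds}\label{lower}

Let $\varsigma(\LL)$ be the infimum of all $\sigma$ such that \eqref{mh} holds for every $p\in(1,\infty)$. By \cite{MMN} and Theorem \ref{mult}, in the nilpotent case
\[
\frac{\dim G}2\le\varsigma(\LL)\le\frac{D-1}2 .
\]
Here $D\ge4$, and the two bounds coincide on the product of $\R^{D-4}$ and the three-dimensional Heisenberg group. So, for every $D\geq 4$, the largest value of $\varsigma(\LL)$ in the nilpotent case is exactly $(D-1)/2$. We now turn to groups with $D$ much larger than $\dim G$.

From here on we are in the stratified case, $X_1,\dots,X_k$ is an orthonormal basis of $\fg_1$, and $\lambda$ is a large parameter. Given $E_0>0$, let $M^\lambda$ be the kernel of $e^{-i\lambda\LL}\psi(\LL/E_0)$; note that $\psi(1)=1$. We shall use the following implication:
\begin{equation}\label{crit}
\|M^\lambda\|_1\gtrsim\lambda^A\ \text{ for all large }\lambda\quad\Longrightarrow\quad\varsigma(\LL)\ge A .
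\end{equation}
To see it, let $\sigma>\varsigma(\LL)$. Applying the operator to the kernel of a fixed smooth spectral cutoff, we get $\|M^\lambda\|_p\lesssim\lambda^\sigma$ for $1<p<\infty$. Theorem \ref{main} gives $\|\,|\cdot|M^\lambda\|_1\lesssim\lambda^D$. We split $G$ at $|x|=\lambda^D$ and use H\"older's inequality, to obtain $\|M^\lambda\|_1\lesssim\lambda^{\sigma+D^2/p'}$. Then we let $p\to1$.

Let $G_0$ be the normal subgroup whose Lie algebra $\fg_0$ is spanned by $X_2,\dots,X_k$ and $[\fg,\fg]$. Write $x=\exp(\theta(x)X_1)x_0$ with $x_0\in G_0$. Given a unitary representation $\pi$ of $G$ on $\HH$, with space of smooth vectors $\HH^\infty$, put
\[
H(\zeta)=\sum_{j=1}^k\big(\zeta_j-i\,d\pi(X_j)\big)^2,\qquad\zeta\in\R^k.
\]
Thus $H(a,0)=d\pi_a(\LL)$ for $a\in\R$, where $\pi_a=e^{ia\theta}\pi$. This operator is essentially self-adjoint on $\HH^\infty$, and $\pi_a(p_t)=e^{-tH(a,0)}$. Since $G$ is amenable, uniform approximation by polynomials in $e^{-\xi}$ shows that $\pi_a(M)=m(H(a,0))$ whenever $M$ is the kernel of $m(\LL)$ and $m\in C_c^\infty(\R)$.

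\begin{lem}\label{branch}
Suppose that $\pi$ is irreducible on $G_0$. Then there are a smooth function $E_1$ on $\R$ and a smooth map $a\mapsto\phi_a\in\HH^\infty$ such that $\|\phi_a\|=1$ and $H(a,0)\phi_a=E_1(a)\phi_a$. Moreover there is $a_0$ with $E_1(a_0)>0$ and $E_1'(a_0)\ne0$.
\end{lem}

\begin{proof}
We have $\pi_a(p_1)=\int_\R e^{ia\theta}A(\theta)\,d\theta$, where
\[
A(\theta)=\pi(\exp\theta X_1)\int_{G_0}p_1(\exp(\theta X_1)x_0)\,\pi(x_0)\,dx_0 .
\]
An irreducible unitary representation of a nilpotent Lie group maps integrable functions to compact operators \cite{CG}. So $A(\theta)$ is compact, and it is continuous and integrable in norm. Hence $H(a,0)$ has compact resolvent and, by the Riemann--Lebesgue lemma, the bottom of its spectrum tends to infinity as $|a|\to\infty$.

Next, $H(a,0)=H(0)-2ia\,d\pi(X_1)+a^2$ and $\|d\pi(X_1)\phi\|^2\le\langle H(0)\phi,\phi\rangle$. So $H(a,0)$ is a self-adjoint holomorphic family of type (A) with compact resolvent. By Rellich's theorem \cite[Theorem VII.3.9]{Kato}, its eigenvalues and normalized eigenvectors can be chosen analytic on $\R$. Take one such pair $E_1(a),\phi_a$. The function $E_1$ is non-negative and non-constant, which provides $a_0$. Smoothness with values in $\HH^\infty$ follows from $\phi_a=e^{E_1(a)}\pi(e^{ia\theta}p_1)\phi_a$, since $p_1$ is a Schwartz function.
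\end{proof}

Our first examples are filiform groups. Their Lie algebras have a basis $X_1,Y_1,\dots,Y_{2n},Z$, with non-zero brackets
\begin{equation}\label{fili}
[X_1,Y_j]=Y_{j+1}\quad(j<2n),\qquad[Y_j,Y_{2n+1-j}]=(-1)^jZ .
\end{equation}
They are stratified, with first layer spanned by $X_1$ and $X_2=Y_1$.

\begin{theo}\label{quad}
On the group \eqref{fili}, which has dimension $2n+2$, we have $\varsigma(\LL)\ge\lfloor n^2/2\rfloor$.
\end{theo}

\begin{proof}
Here $G_0$ is a Heisenberg group. Take its Schr\"odinger representation on $L^2(\R^n)$ in which $Y_1,\dots,Y_n$ act by multiplication. Extend it to a representation $\pi$ of $G$ by means of the metaplectic operators associated with $e^{\theta\ad X_1}$. Smooth vectors of $\pi$ are Schwartz functions.

The block of $e^{\theta\ad X_1}$ which maps the span of $Y_1,\dots,Y_n$ to that of $Y_{n+1},\dots,Y_{2n}$ is
\[
B(\theta)=\Big(\frac{\theta^{\,n+i-j}}{(n+i-j)!}\Big)_{i,j=1}^n,\qquad\det B(\theta)=\theta^{n^2}\det B(1).
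\]
Identify $Y_j$ with $\tau^{2n-j}/(2n-j)!$, so that $\ad X_1=d/d\tau$. An element of $\ker B(1)$ is then a polynomial of degree less than $2n$ which vanishes to order $n$ at both $0$ and $1$. Hence $\det B(1)\ne0$.

By \cite[Theorem 4.53]{Fol}, the operator $\pi(\exp\theta X_1)$ has an integral kernel of constant modulus $C|\det B(\theta)|^{-1/2}$. The group $G_0$ acts by isometries of $L^1(\R^n)$. Therefore, for fixed Schwartz functions $\phi$ and $\phi'$,
\[
|\langle\pi(x)\phi,\phi'\rangle|\lesssim(1+|\theta(x)|)^{-n^2/2}.
\]
Apply Lemma \ref{branch} and put $E_0=E_1(a_0)$. Then
\[
e^{-i\lambda E_1(a)}\psi(E_1(a)/E_0)=\int_GM^\lambda(x)\,e^{ia\theta(x)}\langle\pi(x)\phi_a,\phi_a\rangle\,dx .
\]
Differentiate $j=\lfloor n^2/2\rfloor$ times at $a_0$. The right-hand side gives $O(\|M^\lambda\|_1)$. The left-hand side gives a quantity whose modulus is asymptotic to $|\lambda E_1'(a_0)|^j$. Now use \eqref{crit}.
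\end{proof}

\rem In the nilpotent case $D\le1+\frac12\dim G\,(\dim G-1)$, so $\varsigma(\LL)\le\frac14(\dim G)^2$. Thus the quadratic growth in Theorem \ref{quad} is optimal, up to a factor which tends to $2$.
\smallskip

For the second family we need wave packets. The next lemma is a version of the standard WKB construction for operator-valued symbols. Scalar constructions of this kind were used for lower bounds in \cite{MMN}.

\begin{lem}\label{wkb}
Suppose that $\pi(\exp Z)=e^{i\mu_0(Z)}$ for $Z\in\fz=\fg_s$. Let $E:\R^k\to\R$ and $\phi:\R^k\to\HH^\infty$ be smooth, with $\|\phi\|=1$ and $H\phi=E\phi$. Let $(x(\tau),\xi(\tau))\in G\times\fg^*$ solve Hamilton's equations
\begin{equation}\label{ham}
\dot x=\sum_j\partial_jE(\zeta)X_j,\qquad\dot\xi(Y)=\sum_j\partial_jE(\zeta)\,\xi([X_j,Y]),\qquad\zeta_j=\xi(X_j),
\end{equation}
with $x(0)=e$ and $E_0=E(\zeta(0))>0$. Let $\tau_0>0$ be sufficiently small, and let $U$ be any neighbourhood of $x(\tau_0)$. Then for all large $\lambda$ there are $f,f'\in C_c^\infty(G;\HH)$, with bounded $L^2$ norms, such that
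\[
|\langle f*M^{\lambda\tau_0},f'\rangle|\ge\tfrac12,\qquad(\supp f)^{-1}\supp f'\subset\lambda\cdot U,\qquad\big\|\,\|\mu-\mu_0\|^j\hat f\,\big\|_2\lesssim\lambda^{-j}\quad(j\in\N).
\]
\end{lem}

\begin{proof}
By the method of characteristics, the equation $\partial_\tau S+E(X_1S,\dots,X_kS)=0$ has a smooth real solution near $(0,e)$ whose differential in $x$ at $(0,e)$ is $\xi(0)$. In the rest of the proof $E$, $H$, $\phi$ and their derivatives $\partial_j=\partial/\partial\zeta_j$ are evaluated at $(X_1S,\dots,X_kS)$. The curve $x(\tau)$ is the integral curve through $e$ of the time-dependent field $\sum\partial_jE\,X_j$.

Let $a$ solve $\partial_\tau a+\sum\partial_jE\,X_ja=0$, with a smooth initial value of $L^2$ norm one supported near $e$. Then $\|a(\tau,\cdot)\|_2=1+O(\tau)$, uniformly in the initial value. Put
\[
f_\tau(x)=\lambda^{-D/2}\,\pi(x)\Big[e^{i\lambda S}\Big(a\phi-\frac i\lambda\sum_j(X_ja)\,\partial_j\phi\Big)\Big](\tau,\lambda^{-1}\cdot x).
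\]
After conjugation by $\pi(x)$, by the dilation and by $e^{i\lambda S}$, the operator $i\partial_\tau-\lambda\LL$ becomes
\[
\lambda(E-H)+i\Big(\partial_\tau+\sum_j\partial_jH\,X_j+\sum_jX_j^2S\Big)+\lambda^{-1}\sum_jX_j^2 .
\]
Apply this to the amplitude of $f_\tau$. The term of order $\lambda$ vanishes. In the term of order one the derivatives of $a$ cancel, by the transport equation and the identity $(\partial_jH)\phi=(\partial_jE)\phi+(E-H)\partial_j\phi$. Therefore
\[
\|(i\partial_\tau-\lambda\LL)f_\tau\|_2\le C_1+O(1/\lambda),
\]
where $C_1$ does not depend on $a$. By Duhamel's formula, $\|f_{\tau_0}-e^{-i\lambda\tau_0\LL}f_0\|_2\le C_1\tau_0+O(1/\lambda)$. The same conjugation gives
\[
\|f_0-\psi(\LL/E_0)f_0\|_2\lesssim\|(\LL-E_0)f_0\|_2\le\sup_{\supp a(0,\cdot)}|E-E_0|+O(1/\lambda).
\]
Take $f=f_0$ and $f'=f_{\tau_0}$. The first two assertions hold if we choose first $\tau_0$ small, then the support of $a(0,\cdot)$ small, and finally $\lambda$ large. The third holds because each application of $Z-i\mu_0(Z)$, $Z\in\fz$, to $f_0$ produces a factor $O(\lambda^{1-s})$.
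\end{proof}

Fix integers $s\ge2$, $q\ge4s$ and $n\ge q+s$. Let $\VV=\C^q\oplus\C^n$, with elements $v=(v',v'')$ and Hermitian product $\langle v,w\rangle=w^*v$. Let $\fz=\R\oplus\C^{n\times q}$. We identify $\mu\in\fz^*$ with a pair $(\gamma,\beta)$ by $\mu(z_0,z_1)=\gamma z_0+\re\tr(\beta^*z_1)$, and we put
\[
\omega(v,w)=\big(\im\langle v,w\rangle,\ i(w''v'^*-v''w'^*)\big)\in\fz,\qquad
J_\mu=\begin{pmatrix}\gamma I&\beta^*\\ \beta&\gamma I\end{pmatrix}.
\]
Then $\mu(\omega(v,w))=\im\langle J_\mu v,w\rangle$. Let $\fg=\R X_1\oplus\VV^{(1)}\oplus\dots\oplus\VV^{(s-1)}\oplus\fz$, where the $\VV^{(j)}$ are copies of $\VV$, with non-zero brackets
\begin{equation}\label{alg}
[X_1,v^{(j)}]=(iv)^{(j+1)}\quad(j\le s-2),\qquad[v^{(j)},w^{(s-j)}]=\omega(v,w).
\end{equation}
The Jacobi identity follows from $\omega(iv,w)+\omega(v,iw)=0$. The values of $\omega$ span $\fz$, because $\mu\mapsto J_\mu$ is injective. So $\fg$ is stratified of step $s$, with $\fg_1=\R X_1\oplus\VV^{(1)}$. We take for $X_2,\dots,X_k$ a real orthonormal basis of $\VV^{(1)}$. We have
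\begin{equation}\label{count}
\dim G=2nq+2(s-1)(n+q)+2,\qquad D=s(2nq+1)+s(s-1)(n+q)+1 .
\end{equation}
As in the example of Yang \cite{Yang}, the large contributions will come from frequencies near which $J_\mu$ degenerates.

\begin{theo}\label{large}
On the group \eqref{alg} we have $\varsigma(\LL)\ge s(q-4s+4)(n-q-s+1)$.
\end{theo}

\begin{proof}
Put $A=(q-4s+4)(n-q-s+1)$. We construct a wave which reaches points where the matrix $z_1$ has large rank, and then we use the action of $U(n)$.

\step1 We choose the representation. Fix $\beta_0$ with $\beta_0^*\beta_0=I$, and let $\mu_0=(1,\beta_0)$. The space $W=\ker J_{\mu_0}$ has the orthogonal basis $e_l=(\epsilon_l,-\beta_0\epsilon_l)$, where $\epsilon_1,\dots,\epsilon_q$ is the standard basis of $\C^q$. The quotient of $\fg_0$ by the ideal $W^{(1)}\oplus\dots\oplus W^{(s-1)}\oplus\ker\mu_0$ of $\fg$ is a Heisenberg algebra, on which $X_1$ acts by a symplectic derivation. The Schr\"odinger and metaplectic representations thus give a representation $\pi$ of $G$. It is irreducible on $G_0$, equals $e^{i\mu_0}$ on $\exp\fz$, and satisfies $d\pi=0$ on $W^{(1)}$. Let $E_1,\phi_a,a_0$ be as in Lemma \ref{branch}, and put $c=E_1'(a_0)\neq0$.

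Write $\zeta=(a,\zeta')\in\R\oplus\VV$, and let $\Pi_W$ be the orthogonal projection onto $W$. The range of $J_{\mu_0}$ is $W^\perp$. So there is $Y\in\VV^{(s-1)}$, depending linearly on $\zeta'$, such that
\[
\mu_0([Y,w^{(1)}])=\re\langle\zeta'-\Pi_W\zeta',w\rangle,\qquad w\in\VV .
\]
Since $[Y,X_1]=0$, we get $H(\zeta)=\pi(\exp Y)H(a,0)\pi(\exp Y)^{-1}+\|\Pi_W\zeta'\|^2$. So Lemma \ref{wkb} applies with
\[
E(\zeta)=E_1(a)+\|\Pi_W\zeta'\|^2,\qquad\phi(\zeta)=\pi(\exp Y)\phi_a .
\]

\step2 We choose the trajectory. Write $\xi(X_1)=a$, $\xi(w^{(j)})=\re\langle\xi_j,w\rangle$, $\xi|_\fz=\mu_1$ and $v=2\Pi_W\xi_1$. The second equation in \eqref{ham} says that $\mu_1$ is constant and that
\[
\dot a=-\re\langle\xi_2,iv\rangle,\qquad\dot\xi_j=-iE_1'(a)\xi_{j+1}\quad(j\le s-2),\qquad\dot\xi_{s-1}=-iJ_{\mu_1}v,
\]
where the first equation reads $\dot a=0$ if $s=2$. Let $\Gamma$ be the diagonal matrix with entries $\Gamma_l=\frac12l^{s-1}c^{2-s}$, and let $\mu_1=(0,-\beta_0\Gamma)$. Then $J_{\mu_1}e_l=\Gamma_le_l$, and a solution is
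\[
a=a_0,\qquad\xi_j(\tau)=\sum_{l=1}^q(l/c)^{j-1}e^{-il\tau}e_l .
\]
Use on $G$ the coordinates $x=\exp(\theta X_1)\exp(y_1^{(1)}+\dots+y_{s-1}^{(s-1)}+z)$, with $z=(z_0,z_1)$. The first equation in \eqref{ham} becomes
\[
\dot\theta=c,\qquad\dot y_1=v,\qquad\dot y_{j+1}=-icy_j,\qquad\dot z=\tfrac12\omega(y_{s-1},v).
\]
Hence $y_{s-1}(\tau)$ is the sum of $\sum_li\Gamma_l^{-1}e^{-il\tau}e_l$ and a polynomial of degree at most $s-2$. The contribution of the first summand to $z(2\pi)$ is $2\pi\sum_l\Gamma_l^{-1}\omega(ie_l,e_l)$. Its matrix component is $-4\pi\beta_0\Gamma^{-1}$, which has rank $q$. The contribution of the polynomial is a sum of $s-1$ values of $\omega$, whose matrix components have rank at most $2$. So $z_1(2\pi)$ has rank at least $q-2s+2$. By analyticity, the same is true of $z_1(\tau_0)$ for all small $\tau_0>0$.

Fix such a $\tau_0$, small enough for Lemma \ref{wkb}. Choose a compact neighbourhood ${\mathcal Z}$ of $z_1(\tau_0)$ which is invariant under left multiplication by $U(n)$ and consists of matrices of rank at least $q-2s+2$. Let $U=\{x:z_1\in{\mathcal Z}\}$, so that $\lambda\cdot U=\{x:z_1\in\lambda^s{\mathcal Z}\}$. Put $M=M^{\lambda\tau_0}\chi_{\lambda\cdot U}$ and
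\[
{\mathcal N}(\mu)=\int\Big|\int M(\theta,y,z)e^{-i\mu(z)}dz\Big|\,d\theta\,dy .
\]
Let $f,f'$ be given by Lemma \ref{wkb}. The support property shows that $\langle f*M^{\lambda\tau_0},f'\rangle=\langle f*M,f'\rangle$. By Plancherel's theorem in $z$ and Young's inequality on $G/\exp\fz$,
\begin{equation}\label{half}
\frac12\le\int_{\fz^*}{\mathcal N}(\mu)\,\|\hat f(\mu,\cdot)\|_2\,\|\hat{f'}(\mu,\cdot)\|_2\,d\mu .
\end{equation}

\step3 We show that
\begin{equation}\label{decay}
{\mathcal N}(\mu)\lesssim\lambda^{-sA}\|M\|_1\qquad\text{if }\|\mu-\mu_0\|\le\tfrac12 .
\end{equation}
Each $R\in U(n)$ defines an automorphism of $G$ by $y_j''\mapsto Ry_j''$ and $z_1\mapsto Rz_1$, the other coordinates being fixed. It preserves $\LL$ and $U$, and hence $M$. Fix $y$. Choose a subspace $F\subset\C^n$ of dimension $n'=n-s+1$ orthogonal to $y_1'',\dots,y_{s-1}''$, with orthogonal projection $\Pi$. In the inner integral defining ${\mathcal N}$ we may replace the exponential by its average over $R\in U(F)$. The modulus of this average is
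\begin{equation}\label{bessel}
\Big|\int_{U(F)}e^{-i\lambda^s\re\tr(RB)}\,dR\Big|,\qquad B=\lambda^{-s}\,\Pi z_1\beta^*|_F .
\end{equation}
For the $\mu$ under consideration $\beta$ has rank $q$, so $z_1\beta^*$ has the same rank as $z_1$. Compression to $F$ lowers the rank by at most $2(s-1)$. Thus, if we identify $F$ isometrically with $\C^{n'}$, then $B$ lies in a fixed compact set of matrices whose ranks are between $q-4s+4$ and $q$.

At a critical point $R$ of the phase $\re\tr(RB)$ the matrix $RB$ is Hermitian. Let $b_1,\dots,b_{n'}$ be its eigenvalues. In a basis of eigenvectors, the Hessian is the quadratic form
\[
\tr(X^2RB)=-\sum_jb_j|X_{jj}|^2-\sum_{j<l}(b_j+b_l)|X_{jl}|^2,\qquad X^*=-X .
\]
There are at least $A$ pairs $j<l$ for which exactly one of $b_j,b_l$ vanishes. So the Hessian has rank at least $2A$. We use a finite partition of unity in $(R,B)$, and near each critical point we apply the method of stationary phase with parameters \cite[Theorem 7.7.6]{Hor2} in $2A$ of the variables. This shows that \eqref{bessel} is $O(\lambda^{-sA})$, uniformly in $B$, and proves \eqref{decay}.

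For the remaining $\mu$ we use ${\mathcal N}(\mu)\le\|M\|_1$ and the last assertion of Lemma \ref{wkb}. Then \eqref{half} gives $1\lesssim\lambda^{-sA}\|M^{\lambda\tau_0}\|_1$, and the theorem follows from \eqref{crit}.
\end{proof}

\begin{coro}\label{ratio}
For each $s\ge2$ there is a sequence of stratified groups of step $s$, with homogeneous sub-Laplacians $\LL$, along which $D\to\infty$, $D/\dim G\to s$ and
\[
\frac D2-C_sD^{2/3}\le\varsigma(\LL)\le\frac{D-1}2 .
\]
Consequently the supremum of $\varsigma(\LL)/\dim G$, over all homogeneous sub-Laplacians on stratified groups of step $s$, equals $s/2$. No inequality $\varsigma(\LL)\le c_1D+c_2\dim G$ with $c_1<1/2$ holds on all stratified groups.
\end{coro}

\begin{proof}
Take $n=q^2$ and let $q\to\infty$. By \eqref{count} and Theorem \ref{large},
\[
\dim G=2q^3+O(q^2),\qquad D=2sq^3+O(q^2),\qquad\varsigma(\LL)\ge sq^3-O(q^2).
\]
The upper bounds follow from Theorem \ref{mult} and $D\le s\dim G$. An inequality as in the last assertion would give $s/2\le c_1s+c_2$ for all $s$.
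\end{proof}

\rem We do not know whether the order $\frac12\max\{d,D\}$ can be lowered for every sub-Laplacian on every Lie group of polynomial growth with $\max\{d,D\}>\dim G$. Theorem \ref{main} gives no gain on groups which are not admissible, nor when $d\ge D$ outside the stratified case.

\end{document}
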